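\documentclass[10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{defiprop}[prop]{Definition-Proposition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\B}{\mathbb B}
\newcommand{\Qb}{\overline{\Q}}\newcommand{\Ocal}{\mathcal O}
\newcommand{\Hcal}{\mathcal H}\newcommand{\Ucal}{\mathcal U}\newcommand{\Ecal}{\mathcal E}
\newcommand{\SU}{\operatorname{SU}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}\newcommand{\End}{\operatorname{End}}
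\newcommand{\rank}{\operatorname{rank}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tors}{\mathrm{tors}}

\title{The Demjanenko--Manin method on ball quotients, with applications to torsion and isogenies of abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove analogues of Mazur's theorems on torsion and on isogenies of prime degree for principally polarised abelian threefolds with multiplication by an imaginary quadratic field $F$ of odd discriminant, over number fields not containing $F$. These threefolds have two moduli. The bounds depend only on the degree of the base field and on the rank of one fixed elliptic curve over an extension of bounded degree. For $F\neq\Q(\sqrt{-3})$, they imply bounds depending only on the base field and on the number of places of non-semistable reduction. For $F=\Q(\sqrt{-3})$, they apply to the jacobians of all Picard curves.
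\end{abstract}

\section*{Introduction}

A central reason to study points on modular varieties is to obtain statements on abelian varieties which are uniform in the variety. The models are the theorems of Mazur \cite{Mazur} and Merel \cite{Merel} on isogenies and torsion of elliptic curves. Runge's method contributes to this subject through the work of Bilu and Parent \cite{BP}, and Le Fourn \cite{LeFourn} carried it to Siegel modular threefolds, using theta constants as auxiliary functions. Its strength is that it limits only the \emph{number} of bad places. But it has to count every place where the point meets the divisors at infinity, and a torsion point of large prime order forces degeneration at all small primes.

The goal of this paper is to obtain the same kind of uniformity over a base of dimension two, with no restriction on the places of semistable degeneration. Let $F$ be an imaginary quadratic field of odd discriminant. We consider \emph{Picard threefolds}, that is, principally polarised abelian threefolds with multiplication by $\Ocal_F$ of signature $(2,1)$. Such a threefold is \emph{generic} if it has no other geometric endomorphisms.

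Let us first recall what is known for a fixed prime $\ell$. Manin \cite{Manin} bounded the $\ell$-primary torsion of elliptic curves over a given number field, and Cadoret and Tamagawa \cite{CT} did so for every one-parameter family of abelian varieties. For $F\ne\Q(\sqrt{-3})$ and $\ell$ inert in $F$, Dimitrov and Ramakrishnan \cite{DR} bounded the powers of $\ell$ modulo which a non-CM Picard threefold has a full rational flag, provided that it is semistable outside a fixed set or that a certain quadratic character is trivial. They apply Faltings' theorem to a Picard modular surface of level a power of $\ell$, so their bound depends on $\ell$, on the field and on the set. Here we let all three vary.

\begin{thmintro}[Corollary \ref{corplaces}]
Let $F\ne\Q(\sqrt{-3})$, let $k$ be a number field not containing $F$ and let $s\ge0$. There is a constant $C$ such that every Picard threefold $A/k$ which is semistable at all but at most $s$ places satisfies
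\[ |A(k)_\tors|\le C \]
and, if it is generic, has no $k$-rational isogeny of prime degree larger than $C$.
\end{thmintro}

This follows by descent from Theorem \ref{thmmazur}, which holds for all Picard threefolds: large torsion, or an isogeny of large prime degree, forces a \emph{fixed} elliptic curve to have large rank over a field of bounded degree. For $F=\Q(\sqrt{-3})$, the statement on torsion takes the following form.

\begin{thmintro}[Corollary \ref{corpicard}, simplified]
There is a number field $K_0$ with the following property. Let $k$ be a number field of degree at most $d$ not containing $\sqrt{-3}$, and $J$ the jacobian of $y^3=f(x)$, where $f\in k[x]$ is a quartic of discriminant $\Delta\neq0$. If $y^2=x^3+1$ has rank at most $r$ over $kK_0(\Delta^{1/6})$, then $|J(k)_\tors|$ is bounded in terms of $d$ and $r$ only.
\end{thmintro}

Let us explain the principle. A rational point of order $N$ on $A$ gives a filtration of $A[N]$ whose middle piece is, up to a twist, the $N$-torsion of an elliptic curve $E$ with complex multiplication by $F$. We glue $A$ and $E$ along this piece, as Frey and Kani \cite{FK} glue two elliptic curves. This puts \emph{all the levels} $N$ on finitely many ball quotients of dimension three. Gradients of theta functions, as in Shimura's work \cite{Sh79}, provide maps from these quotients to $E$. Since the glued fourfold is not simple, it has infinitely many Hecke translates defined over the same field, hence gives as many points of $E$ as we wish over that field. Finally, the method of Demjanenko \cite{Dem} and Manin \cite{Manin}, in a higher-dimensional form close to Habegger's bounded height theorem \cite{Hab}, shows that the rank of these points tends to infinity with $N$.

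We do not obtain the full uniform boundedness conjecture for these families, since the dependence on the rank remains. It would disappear if the rank of $E$ were bounded over number fields of bounded degree. The constants are not made explicit.

The paper is organised as follows. Section \ref{secnot} fixes the notations and section \ref{seckey} contains the height argument. In section \ref{secball} we build the maps to $E$ and prove that their Hecke translates are independent. Section \ref{secglue} is devoted to the gluing. The main result is proved in section \ref{secmain}, and the statements above are deduced from it in section \ref{secappl}.

\section{Notations and preliminary notions}\label{secnot}

\begin{itemize}
\item Number fields are subfields of $\C$, $G_K$ is the absolute Galois group of $K$ and $\nu$ is the cyclotomic character.
\item $F$ is imaginary quadratic of odd discriminant $-D$, with ring of integers $\Ocal=\Z[\tau]$, where $\delta=i\sqrt D$ and $\tau=(1+\delta)/2$. All constants may depend on $F$.
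\item $E$ is an elliptic curve with multiplication by $\Ocal$, acting on the Lie algebra by the inclusion $\Ocal\subset\C$. It is defined over a number field $K_0\supset F$, to be enlarged below, and $\psi:G_{K_0}\to\widehat\Ocal^\times$ is the action on its torsion. For $D=3$ we take $y^2=x^3+1$.
\item A sequence of points in an irreducible variety is \emph{generic} if every proper closed subset contains only finitely many of its terms.
\end{itemize}

\begin{defi}[Picard varieties]
A \emph{Picard variety} over a field $K\supset F$ is a polarised abelian variety with an action of $\Ocal$ defined over $K$, on which the Rosati involution is conjugation, such that $a\in\Ocal$ has eigenvalues $(a,\dots,a,\bar a)$ on the Lie algebra. A \emph{Picard threefold} is a principally polarised Picard variety $A$ of dimension $3$. It is \emph{generic} if $\End(A_{\Qb})=\Ocal$. If $k\not\supset F$, a Picard threefold over $k$ is an abelian threefold over $k$ with such a structure over $kF$.
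\end{defi}

The Riemann form of a Picard variety of dimension $g$ is $\langle x,y\rangle=\Tr_{F/\Q}(h(x,y)/\delta)$ for a unique $\Ocal$-valued hermitian form $h$ on its homology, of signature $(g-1,1)$. The Weil pairings satisfy $e_N(ax,y)=e_N(x,\bar ay)$.

\begin{defiprop}[The field $K_A$]\label{defKA}
Let $A$ be a Picard threefold over $K\supset K_0$ and $\rho_A$ the action of $G_K$ on its adelic Tate module.

$(a)$ The character $\chi_A=(\det_\Ocal\rho_A)/(\psi\nu)$ has values in $\Ocal^\times$.

$(b)$ For a prime $q\mid D$ and $\mathfrak q$ above $q$, the group $G_K$ acts on the quadratic space $T_qA/\mathfrak qT_qA$ by similitudes. Modulo scalars, this gives a morphism to $\SO_3(\F_q)\cong\operatorname{PGL}_2(\F_q)$. We denote by $\varepsilon_{A,q}$ the quadratic character obtained by dividing by $\operatorname{PSL}_2(\F_q)$.

$(c)$ Let $K_A/K$ be the extension cut out by $\chi_A$ and the $\varepsilon_{A,q}$. It is abelian of bounded degree and of exponent dividing $|\Ocal^\times|$. It is unramified at every place not dividing $D$ where $A$ is semistable and $E$ has good reduction.
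\end{defiprop}

\begin{rem}
The determinant of $\rho_A$ is studied in \cite{FG}. The characters $\varepsilon_{A,q}$ are those of \cite{DR}, where their use is attributed to Gross.
\end{rem}

\begin{proof}
The $F$-Hodge structures $H_1(E,\Q)(1)$ and $\bigwedge^3_FH_1(A,\Q)$ have rank one and the same type, so the $F$-line of $F$-linear maps between them consists of Hodge classes. These are absolute Hodge, hence the line is stable under $G_K$ in the adelic realisation (\cite{Deligne}, Proposition 2.9 and Theorem 2.11). Thus $\chi_A$ has values in $F^\times\cap\widehat\Ocal^\times$. For $(c)$, inertia at such a place acts unipotently on $T_qA$, hence with determinant $1$ and through a pro-$q$ group, and $q$ is odd.
\end{proof}

\section{The key result on heights}\label{seckey}

Let $dz$ be a nonzero invariant differential on $E$. To $a\in\C^m$ we associate the form $\sum a_jdz_j$ on $E^m$. We denote by $\hat h$ the N\'eron--Tate height on $E$, and its sum over the coordinates on $E^m$. The following is a simple variant of the arguments of \cite{Hab}.

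\begin{prop}[Demjanenko--Manin method in all dimensions]\label{propkey}
Let $m>r$ and let $Y\subset E^m$ be an irreducible subvariety over $\Qb$, of dimension $n\ge1$. Assume that for every subspace $R\subset\C^m$ of codimension $r$, the forms associated to $R$ generate the cotangent space of $Y$ at some smooth point. Then there is no generic sequence $(P_i)$ in $Y(\Qb)$ of bounded degree such that the coordinates of each $P_i$ span an $\Ocal$-module of rank at most $r$.
\end{prop}

\begin{proof}
Suppose there is one. By Northcott's theorem, $\hat h(P_i)\to\infty$.

The space $E(\Qb)\otimes\R$ is a vector space over $\Ocal\otimes\R=\C$, on which $\hat h$ is a hermitian form. For a hermitian form $Q=\sum\pm|l_k|^2$ on $\C^m$, with $l_k$ linear, put $\hat h_Q(P)=\sum\pm\hat h(l_k(P))$. This is linear and increasing in $Q$, and $|\hat h_Q|\le\|Q\|\hat h$. The forms with coefficients in $F$ make up $\operatorname{NS}(E^m)\otimes\Q$, and for them $\hat h_Q$ is a height associated to $Q$, up to normalisation.

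The linear relations between the coordinates of $P_i$ contain a subspace $R_i\subset\C^m$ of codimension $r$. Choose an orthonormal basis of $R_i$ and let $Q_i$ be the sum of the squared moduli of its elements. After extraction, these bases converge to a basis of a subspace $R$, and $Q_i\to Q$. As $\hat h_{Q_i}(P_i)=0$,
\begin{equation}\label{eqsmall}
\hat h_Q(P_i)=o(\hat h(P_i)).
\end{equation}
The class $Q$ is represented by a semipositive $(1,1)$-form which, by hypothesis, is positive on $Y$ at some point. Hence $Q$ is nef and $Q^n\cdot Y>0$, so $Q$ is big on $Y$. Bigness being an open condition, there are $\epsilon>0$ and a rational class $Q'\le Q-\epsilon\operatorname{Id}$ which is big on $Y$. Then $\hat h_{Q'}$ is bounded below outside a proper closed subset of $Y$, whereas $\hat h_{Q'}(P_i)\to-\infty$ by \eqref{eqsmall}.
\end{proof}

\section{Ball quotients and their maps to $E$}\label{secball}

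For each prime $q\mid D$, fix a prime $c_q\nmid6D$ which is not a square modulo $q$, and let $\mathcal C$ consist of $1$ and the $c_q$. An integral hermitian $\Ocal$-lattice $(\Lambda,h)$ is \emph{admissible} if it has signature $(3,1)$ and $\Lambda^\vee/\Lambda\cong\Ocal/c$ for some $c\in\mathcal C$. There are finitely many such lattices up to isometry, and we fix one in this section.

Let $V=\Lambda\otimes\Q$, and let $\B$ be the ball of negative lines in the complex space $V_\R$. For $z\in\B$, the complex structure equal to $i$ on $z^\perp$ and to $-i$ on $z$ makes $V_\R/\Lambda$ a Picard variety $B_z$. Let $\Gamma$ be the subgroup of $\SU(\Lambda)$ acting trivially on $\Lambda^\vee/\Lambda$, and $\Gamma(M)$ its principal congruence subgroup of level $M$. For $M\ge3$ divisible by $c$, the quotient $X(M)=\Gamma(M)\backslash\B$ is a geometric component of the fine moduli scheme of Picard varieties $B$ with an isomorphism $\Lambda/M\Lambda\cong B[M]$.

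\subsection{Theta functions and differential forms}

Choose a $\Z$-lattice $\Lambda\subset\Lambda'\subset\Lambda^\vee$ with $[\Lambda':\Lambda]=c$. It is unimodular for $\langle\,,\rangle$. As $D$ is odd, $\Tr(a)\equiv\Tr(a/\delta)\bmod2$ for $a\in\Ocal$, so that
\[ \alpha(\lambda)=(-1)^{h(c\lambda,c\lambda)} \]
is a semicharacter of $\Lambda'$. The group $\Gamma$ preserves $\Lambda'$ and $\alpha$.

\begin{prop}\label{proptheta}
There are a character $\kappa:\Gamma\to\mu_8$, trivial on a congruence subgroup, and holomorphic $1$-forms $\omega_u$ on $\B$, indexed by $u\in V_\R$, such that:

$(a)$ $\gamma^*\omega_{\gamma u}=\kappa(\gamma)\omega_u$ for $\gamma\in\Gamma$;

$(b)$ $\omega_{u+\lambda}=\alpha(\lambda)e^{i\pi\langle u,\lambda\rangle}\omega_u$ for $\lambda\in\Lambda'$;

$(c)$ $\omega_u\ne0$ for all $u$ in a nonempty open subset of $V_\R$.
\end{prop}

\begin{proof}
Let $\Ucal$ be the tautological line bundle on $\B$ and $\Ecal^+=(V_\R/\Ucal)^*$. The Hodge bundle of the family $(B_z)$ is $\Ecal=\Ecal^+\oplus\Ucal$. We have $\SU(V_\R)$-equivariant isomorphisms $\Omega^1_\B\cong\Ucal\otimes\Ecal^+$ and $\det\Ecal\cong\Ucal^{2}$.

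Let $H_z$ be the positive hermitian form with imaginary part $\langle\,,\rangle$ for the complex structure of $B_z$. Let $\Hcal_z$ be the line of canonical theta functions of $V_\R/\Lambda'$ for the datum $(H_z,\alpha)$. For $\Theta\in\Hcal_z$, put
\[ \Theta_u(w)=\exp\big(-\pi H_z(w,u)-\tfrac\pi2H_z(u,u)\big)\,\Theta(w+u). \]
The functional equation of $\Theta$ gives $\Theta_{u+\lambda}=\alpha(\lambda)e^{i\pi\langle u,\lambda\rangle}\Theta_u$.

Fix a symplectic basis of $\Lambda'$. For the classical normalisation of $\Theta$, the function $\Theta_u$ is a Riemann theta function with constant characteristic, multiplied by a constant and by the exponential of a quadratic form in $w$ (\cite{BL}, section 8.5). This normalisation makes $\Hcal$ a holomorphic line bundle, and the restriction to $z^\perp$ of the differential of $\Theta_u$ at $0$ is a holomorphic section $\nabla_u$ of $\Hcal^{-1}\otimes\Ecal^+$. The group $\Gamma$ acts on $\Hcal$ by $\Theta\mapsto\Theta\circ\gamma^{-1}$, and $\gamma$ carries $\nabla_u$ to $\nabla_{\gamma u}$.

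The theta transformation formula (\cite{BL}, section 8.6) gives a $\Gamma$-equivariant isomorphism
\begin{equation}\label{eqkeyformula}
\Hcal^{-8}\cong(\det\Ecal)^{4}\cong\Ucal^8.
\end{equation}
As $\B$ is simply connected, it has an eighth root $\Hcal^{-1}\cong\Ucal$, which is equivariant up to a character with values in $\mu_8$. This root turns $\nabla_u$ into a section $\omega_u$ of $\Omega^1_\B$ satisfying $(a)$ and $(b)$. For a nonzero $w\in z^\perp$, the derivative of $\Theta_u$ along $w$ at $0$ is
\[ e^{-\pi H_z(u,u)/2}\big(\partial_w\Theta(u)-\pi H_z(w,u)\Theta(u)\big). \]
It is not identically zero, because $H_z(w,u)$ is antiholomorphic and nonconstant in $u$. This proves $(c)$.

It remains to see that $\kappa$ is trivial on a congruence subgroup. In the Weil representation of the symplectic space $V$, the line $\Hcal_z$ is the line of Gaussians attached to $z$. The function $\Theta$ is obtained by applying the theta distribution to the Heisenberg translates of the product of a Gaussian with a finite Schwartz function $\varphi$ determined by $(\Lambda',\alpha)$. Thus $\gamma\in\Gamma$ acts on $\Hcal$ through the real component of its canonical rational lift to the metaplectic group, normalised so that the finite component fixes $\varphi$. By \cite{GR}, Proposition 3.1.1, the rational lift on $\operatorname U(V)(\Q)$ extends to a continuous splitting over $\operatorname U(V)(\mathbb A)$. As $\varphi$ has an open stabiliser, the action of some congruence subgroup on $\Hcal$ extends to a continuous action of $\SU(V_\R)$ through the metaplectic group. The latter preserves \eqref{eqkeyformula} up to a character. Since $\SU(V_\R)$ is perfect and connected, it preserves \eqref{eqkeyformula} and its eighth root.
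\end{proof}

\begin{prop}\label{propalb}
If a congruence subgroup $\Gamma'\subset\Gamma$ fixes a nonzero holomorphic $1$-form $\omega$ on $\B$, there is a nonconstant morphism $\Gamma'\backslash\B\to E$ defined over $\Qb$.
\end{prop}

\begin{proof}
Take a large $M$ with $\Gamma(M)\subset\Gamma'$, and let $\overline X$ be the smooth toroidal compactification of $X(M)$. A boundary component $T$ is an abelian surface with negative normal bundle $\mathcal N$, and it has a neighbourhood isomorphic to a disc bundle in $\mathcal N$. Expand $\omega$ in Laurent series along the fibres. The term of degree $j$ is a section of $\Omega^1(\log T)_{|T}\otimes\mathcal N^{-j}$. The first factor is an extension of trivial bundles, so this term vanishes for $j<0$. The term of degree $0$ has no residue, as it would otherwise define a holomorphic connection on $\mathcal N$. Hence $\omega$ is holomorphic on $\overline X$.

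By Liu's theorem (\cite{Liu}, Theorem 1.1), for a hermitian space of rank at least $3$, the Albanese variety of the toroidal compactification is isogenous to a product of CM abelian varieties defined over $F$ together with their complex multiplication. Their reflex field is then $F$, so over $\Qb$ they are isogenous to powers of $E$. Therefore $\omega$ is a linear combination of forms $\phi^*dz$ with $\phi:\overline X\to E$. Averaging under $\Gamma'/\Gamma(M)$ shows that one of the sums $\sum_\gamma\phi\circ\gamma$ is nonconstant.
\end{proof}

For a large prime $n$, the open set of Proposition \ref{proptheta} $(c)$ contains the points $v/n$ for all $v$ in a translate of $\{0,1,2\}^8\subset\Z^8\cong\Lambda$, and the quadratic form $h(v,v)$ cannot vanish modulo $n$ on such a box. We can thus fix two primes $n_1\neq n_2$, not dividing $2cD$, such that for $n\in\{n_1,n_2\}$ there is $v\in\Lambda$ with $n\nmid h(v,v)$ and $\omega_{v/n}\ne0$. From now on, $M$ is a fixed multiple of $6cD(n_1n_2)^2$ such that $\kappa$ is trivial on $\Gamma(M)$.

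\begin{defiprop}[The maps $\phi_x$]\label{defphi}
Let $x\in\Lambda$ with $h(x,x)$ prime to $n_1$ or to $n_2$, and put
\[ \Gamma_x=\{\gamma\in\ker\kappa\ |\ \gamma x\equiv x\bmod M\Lambda\}. \]
There is a nonconstant morphism $\phi_x:\Gamma_x\backslash\B\to E$, which we choose to depend only on $x$ modulo $M$.
\end{defiprop}

\begin{proof}
Take $n$ and $v$ as above with $n\nmid h(x,x)$, and $a\in\Ocal$ with $h(ax,ax)\equiv h(v,v)\bmod n$. By Witt's theorem and strong approximation, $ax\equiv\gamma v\bmod n\Lambda$ for some $\gamma\in\Gamma$. Hence $\omega_u\ne0$ for $u=ax/n$. For $\gamma\in\Gamma_x$ we have $\gamma u-u\in2n\Lambda$, so $\gamma$ fixes $\omega_u$ by Proposition \ref{proptheta}. We conclude by Proposition \ref{propalb}.
\end{proof}

We now enlarge $K_0$ so that, for every admissible lattice, the points of $E[M]$, the variety $X(M)$, the action of $\Gamma$ on it and the finitely many $\phi_x$ are defined over $K_0$. This field depends only on $F$.

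\subsection{Independence of Hecke translates}

Let $t\nmid M$ be a prime split in $F$. Put $G_t=\SU(V)(\Q_t)\cong\SL_4(\Q_t)$ and $\Lambda_t=\Lambda\otimes\Z_t$, and let $\Gamma^t$ be the group of elements of $\SU(\Lambda[1/t])$ congruent to $1$ modulo $M$. It is a lattice in $\SU(V_\R)\times G_t$, dense in each factor by strong approximation. Let $g\in G_t$ with $g^j\to\infty$, and choose $\gamma_j\in\Gamma^t$ with $\gamma_j\Lambda_t=g^j\Lambda_t$. For $x$ as above, we define
\[ f_j=\phi_x\circ\gamma_j^{-1}:\B\longrightarrow E,\qquad \eta_j=f_j^*dz. \]

\begin{lem}\label{lemmix}
Let $\Pi\subset\Gamma(M)$ be a subgroup with open closure in $G_t$, and $\mathcal K$ a compact subset of the unit tangent bundle $T^1\B$. For $j$ large enough and every $\xi\in\mathcal K$, the function $\pi\mapsto\eta_j(\pi\xi)$ is not constant on $\Pi$.
\end{lem}

\begin{proof}
Let $\eta=\phi_x^*dz$ and give $T^1\B$ an invariant metric. As $\eta\neq0$, there are $\epsilon>0$ and $\xi_\pm\in T^1\B$ such that $\pm\operatorname{Re}\eta>0$ on the ball $B(\xi_\pm,3\epsilon)$. We can assume that $\mathcal K$ lies in a ball $B(\xi_0,\epsilon)$.

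The action of $G_t$ on $\Gamma^t\backslash(T^1\B\times G_t)$ preserves a finite measure and is ergodic, hence mixing by the Howe--Moore theorem \cite{HM}. Apply this to the images of the open sets $B(\xi_0,\epsilon)\times\overline\Pi$ and $B(\xi_\pm,\epsilon)\times\SU(\Lambda_t)$. For large $j$ and each sign, we get $\gamma\in\Gamma^t$, $\xi'\in B(\xi_0,\epsilon)$ and $\pi\in\overline\Pi$ with
\[ \gamma\xi'\in B(\xi_\pm,\epsilon),\qquad\gamma\pi^{-1}g^j\in\SU(\Lambda_t). \]
The last condition is open, so we can take $\pi\in\Pi$. Then $\gamma\pi^{-1}\gamma_j\in\Gamma(M)$, hence $\eta_j(\pi\xi)=\eta(\gamma\xi)$. For $\xi\in\mathcal K$ we have $\gamma\xi\in B(\xi_\pm,3\epsilon)$, so $\operatorname{Re}\eta_j(\pi\xi)$ takes both signs.
\end{proof}

\begin{prop}\label{propindep}
Let $\widetilde Z\subset\B$ be an irreducible analytic subset of dimension $n\geq1$, whose stabiliser $\Pi$ in $\Gamma(M)$ is Zariski dense in $\SU(V)$. Let $r\ge0$ and $m=r+3$. There are indices $j_1,\dots,j_m$ such that, for every subspace $R\subset\C^m$ of codimension $r$, the forms $\sum a_l\eta_{j_l}$ with $a\in R$ generate the cotangent space of $\widetilde Z$ at a general point.
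\end{prop}

\begin{proof}
Every subgroup of finite index of $\Pi$ has open closure in $G_t$, since the Lie algebra of this closure is a nonzero ideal. Fix a relatively compact nonempty open subset $\Omega$ of the smooth locus of $\widetilde Z$, and let $\mathcal K$ be the part of $T^1\B$ above $\overline\Omega$. We choose $j_l$ by induction, applying Lemma \ref{lemmix} to the subgroup $\Pi_l\subset\Pi$ of finite index which fixes $f_{j_1},\dots,f_{j_{l-1}}$.

Given $R$, let $R_l=R\cap\C^l$. Let $b_l=l-\dim R_l$, and let $\varrho_l$ be the generic rank on $\widetilde Z$ of the forms associated to $R_l$. Both sequences are nondecreasing and vanish for $l=0$. Suppose that $\varrho_m<n$. Then $b_m+\varrho_m\le r+2<m$, so there is $l$ with $b_l=b_{l-1}$ and $\varrho_l=\varrho_{l-1}$. In particular $R_l$ contains a vector $a$ with $a_l=1$.

Take $z\in\Omega$ where $R_{l-1}$ has rank $\varrho_l$, and a unit vector $\xi\in T_z\widetilde Z$ killed by $R_{l-1}$. For $\pi\in\Pi_l$, the forms of $R_{l-1}$ have the same rank at $\pi z$ and kill $\pi\xi$. The rank of $R_l$ at $\pi z$ is not larger, so $R_l$ also kills $\pi\xi$. Consequently
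\[ \eta_{j_l}(\pi\xi)=-\sum_{l'<l}a_{l'}\eta_{j_{l'}}(\xi) \]
does not depend on $\pi$, which contradicts the choice of $j_l$.
\end{proof}

\section{From threefolds to fourfolds}\label{secglue}

\begin{defi}[Scalar isotropic points]\label{defscalar}
Let $A$ be a Picard threefold over $K\supset F$. A point $P\in A[N]$ is \emph{scalar isotropic of level $N$} if $\Ocal P\cong\Ocal/N$, if $e_N(P,\tau P)=1$, and if $G_K$ acts on $P$ by a character $\theta:G_K\to(\Z/N)^\times$ which is trivial modulo $\gcd(N,D)$.
\end{defi}

In this section, $K\supset K_0$, the Picard threefold $(A,\lambda_A)$ satisfies $K_A=K$, and $P$ is scalar isotropic of level $N$, a power of a prime $p$.

\begin{prop}[Gluing]\label{propglue}
There are $c\in\mathcal C$ prime to $p$, a Picard variety $B$ over $K$ with admissible lattice $\Lambda$, and an $\Ocal$-linear $K$-isogeny $A\times E\to B$ of degree a power of $p$. This isogeny is injective on $E$, and the polarisation of $B$ pulls back to $N(\lambda_A\times c\lambda_E)$.
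\end{prop}

\begin{proof}
The module $W=\Ocal P$ is totally isotropic. As $\Ocal/N$ is self-injective, the graded pieces of $0\subset W\subset W^\perp\subset A[N]$ are free of rank one over $\Ocal/N$. The group $G_K$ acts by $\theta$ on $W$. Since $\theta$ has values in $(\Z/N)^\times$, it acts by $\nu/\theta$ on $A[N]/W^\perp$. The determinant is $\psi\nu$, so it acts on $W^\perp/W$ by $\psi$.

Let $b\in W^\perp$ generate $W^\perp/W$ and let $b'$ generate $E[N]$. Put $Q(y)=e_N(y,\tau y)$. Then $Q(b)$ and $Q(b')$ are primitive $N$-th roots of unity, and $Q(ay)=Q(y)^{a\bar a}$. The norm $(\Ocal/N)^\times\to(\Z/N)^\times$ is onto if $p\nmid D$, and its image is the group of squares otherwise. Hence there are $c\in\mathcal C$ prime to $p$ and $a\in(\Ocal/N)^\times$ with $Q(b)Q(ab')^c=1$.

The $\Ocal$-module $\mathcal G$ generated by $(P,0)$ and $(b,ab')$ is stable under $G_K$, has order $N^4$ and meets $E$ trivially. It is totally isotropic in $(A\times E)[N]$ for $\lambda_A\times c\lambda_E$. So $N(\lambda_A\times c\lambda_E)$ descends to a polarisation of $B=(A\times E)/\mathcal G$, with kernel $E[c]$.
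\end{proof}

Let $L=H_1(E,\Z)$. It is a primitive sublattice of $\Lambda$ with $[L^\vee:L]=(cN)^2$, and $\Lambda\otimes\Z_\ell=T_\ell A\oplus T_\ell E$ for $\ell\ne p$. Choose $x\in L$ generating $L/ML$. As one of $n_1,n_2$ differs from $p$, the map $\phi_x$ is defined.

\begin{prop}[Rationality]\label{proprat}
Let $B'$ be a Picard variety over $K$, with an isomorphism $B'_\C\cong B_z$. Assume that $G_K$ acts on $\Lambda/M\Lambda=B'[M]$ as it does on $\Lambda/M\Lambda=B[M]$. Then $\phi_x(z)\in E(K)$.
\end{prop}

\begin{proof}
Let $\sigma\in G_K$ and let $\rho(\sigma)$ be its action on $\Lambda/M\Lambda$. The conjugate by $\sigma$ of $[z]\in X(M)$ is the same Picard variety, with its level structure composed with $\rho(\sigma)$. It lies on $X(M)$, which is defined over $K$. It is therefore $[\gamma^{-1}z]$ for an isometry $\gamma$ of $\Lambda$ with $\gamma\equiv\rho(\sigma)\bmod M$. We have to prove that $\gamma\in\Gamma_x$.

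Modulo $M$, the characters $\psi$ and $\nu$ are trivial. Hence $\gamma x\equiv x$ and $\det\gamma\equiv\psi^2\nu(\sigma)\equiv1$. It follows that $\det\gamma=1$ and that $\gamma$ acts trivially on $\Lambda^\vee/\Lambda=c^{-1}L/L$, so $\gamma\in\Gamma$.

By strong approximation, the closure of $\Gamma$ in the finite adelic group is a product $\prod\Gamma_\ell$, with $\Gamma_\ell=\SU(\Lambda\otimes\Z_\ell)$ for $\ell\neq c$. So $\kappa$ is a product of characters $\kappa_\ell:\Gamma_\ell\to\mu_8$ for $\ell\mid M$. The character $\kappa_2$ is trivial, because the reduction of $\Gamma_2$ is the simple group $\SL_4(\F_2)$ or $\SU_4(\F_2)$, whose Lie algebra has no nonzero coinvariants.

For odd $\ell$, the character $\kappa_\ell$ factors through the reduction $\overline\Gamma_\ell$ modulo the radical of $\ell\Ocal$, and it kills unipotent elements. We check that the image $\bar\gamma$ of $\gamma$ is a product of unipotent elements of $\overline\Gamma_\ell$.
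\begin{itemize}
\item If $\ell\nmid cD$, then $\overline\Gamma_\ell$ is $\SL_4(\F_\ell)$ or $\SU_4(\F_\ell)$, which they generate.
\item If $\ell=c$, then $\bar\gamma$ lies in the reduction of $\SU(T_\ell A)\times1\subset\Gamma_\ell$. This is $\SL_3(\F_\ell)$ or $\SU_3(\F_\ell)$, which they also generate.
\item If $\ell\mid D$ and $\ell\ne p$, the reduction of $\SU(T_\ell A)\times1$ is $\SO_3(\F_\ell)$, since $T_\ell A$ has an orthogonal basis. As $\varepsilon_{A,\ell}$ is trivial, $\bar\gamma$ lies in $\operatorname{PSL}_2(\F_\ell)$, which they generate.
\item If $\ell=p$ divides $D$, the eigenvalues of $\bar\gamma$ can be computed on $A\times E$. They are the reductions of $\theta,\psi,\nu/\theta,\psi$ at $\sigma$, all equal to $1$, so $\bar\gamma$ is unipotent.
\end{itemize}
Hence $\kappa(\gamma)=1$.
\end{proof}

\section{The main result}\label{secmain}

\begin{thm}\label{thmmain}
For all integers $d$ and $r$ there is a constant $C(d,r)$ with the following property.

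\textbf{(H1)} Let $K\supset K_0$ be a number field of degree at most $d$ and $A$ a generic Picard threefold over $K$.

\textbf{(H2)} Assume that $A$ has a scalar isotropic point of level $N$.

\textbf{(RC)} Assume the \textbf{rank condition} $\rank E(K_A)\le r$.

Then $N\le C(d,r)$.
\end{thm}

\begin{rem}
The rank condition plays the part of the Runge condition of \cite{LeFourn}: the bound is uniform in all the fields which satisfy it. There is no integrality or tubular hypothesis.
\end{rem}

\begin{proof}
We can replace $K$ by $K_A$, and it is enough to bound the prime powers dividing $N$. Suppose that we have a sequence $(K_i,A_i,N_i)$ as in section \ref{secglue}, with $A_i$ generic, $K_i$ of bounded degree, $\rank E(K_i)\le r$ and $N_i$ a strictly increasing sequence of prime powers. Let $B_i$ be given by Proposition \ref{propglue}. After extraction, they all have the same lattice $\Lambda$. Write $(B_i)_\C=B_{z_i}$, and let $x_i\in L_i\subset\Lambda$ be as in section \ref{secglue}. We can assume that all the $x_i$ are congruent to a fixed $x$ modulo $M$. We can also fix a split prime $t\nmid M$ dividing none of the $N_i$.

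\medskip
\emph{Monodromy.} As $A_i$ is simple, $L_i=\Lambda\cap z_i^\perp$. These lattices have distinct discriminants, so the points $[z_i]\in X(M)$ are distinct. After extraction, they form a generic sequence in an irreducible subvariety $Z$ of positive dimension. Let $\widetilde Z$ be an irreducible component of its preimage in $\B$. Translating by $\Gamma(M)$, we assume that $z_i\in\widetilde Z$.

Let $G\subset\operatorname U(V)$ be the generic Hodge group on $\widetilde Z$. An endomorphism of $V$ commuting with $G$ is a Hodge endomorphism at each $z_i$. Since $A_i$ is generic, it acts by scalars of $F$ on $L_i$ and on $L_i^\perp$. As $L_1\ne L_2$, it is a scalar. Thus the connected reductive group $G$ acts irreducibly on $V\otimes_F\C$. Its Lie algebra contains the derivative $\operatorname{diag}(1,1,1,-1)$ of the Hodge cocharacter. By a theorem of Kostant (\cite{Katz}, Theorem 1.2), an irreducible semisimple subalgebra of $\mathfrak{sl}_4$ containing $\operatorname{diag}(-1,-1,-1,3)$ is $\mathfrak{sl}_4$. Hence $G^{\mathrm{der}}=\SU(V)$.

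The connected algebraic monodromy group of $Z$ is normal in $G^{\mathrm{der}}$ (\cite{Andre}, Theorem 1). It is nontrivial because the period map is not constant. So the stabiliser of $\widetilde Z$ in $\Gamma(M)$ is Zariski dense in $\SU(V)$.

\medskip
\emph{Hecke translates.} The orthogonal projector onto $L_i$ preserves $\Lambda_t=T_tA_i\oplus T_tE$. After extraction, these projectors converge in $\End(\Lambda_t)$. Let $\beta=(t,t^{-1})\in F\otimes\Q_t=\Q_t\times\Q_t$, and let $g_i\in G_t$ act by $\beta^3$ on $L_i$ and by $\beta^{-1}$ on $L_i^\perp$. Then $g_i$ commutes with $G_{K_i}$, and converges to an element $g$ with $g^j\to\infty$. Define $\gamma_j$ and $f_j$ from $g$ and $x$. Take $j_1,\dots,j_m$ as in Proposition \ref{propindep}, and put $f=(f_{j_1},\dots,f_{j_m})$.

For each of these indices $j$ and $i$ large enough, $\gamma_j\Lambda_t=g_i^j\Lambda_t$. The lattice $\gamma_j\Lambda$ agrees with $\Lambda$ away from $t$, so it is stable under $G_{K_i}$ in the adelic Tate module of $B_i$. It defines a Picard variety over $K_i$, isogenous to $B_i$, which $\gamma_j$ identifies with $B_{\gamma_j^{-1}z_i}$. As $\gamma_j\equiv1\bmod M$, Proposition \ref{proprat} applies to it. Therefore
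\[ P_i:=f(z_i)\in E(K_i)^m. \]

\emph{Conclusion.} The map $f$ factors through an algebraic morphism on a finite cover of $X(M)$. The image of $\widetilde Z$ in this cover is an irreducible variety, finite over $Z$, in which the $z_i$ give a generic sequence. Hence $(P_i)$ is a generic sequence in the Zariski closure $Y$ of $f(\widetilde Z)$, which is thus defined over $\Qb$. By Proposition \ref{propindep}, $Y$ has the dimension of $Z$ and satisfies the hypothesis of Proposition \ref{propkey}. But the $P_i$ have bounded degree and their coordinates span modules of rank at most $r$, a contradiction.
\end{proof}

\section{Applications to torsion and isogenies}\label{secappl}

\subsection{Analogues of Mazur's theorems}

\begin{thm}\label{thmmazur}
For all integers $d$ and $r$ there is a constant $C'(d,r)$ with the following property. Let $k\not\supset F$ be a number field of degree at most $d$ and $A$ a Picard threefold over $k$. Put $K=kK_0$ and assume that $\rank E(K_A)\le r$.

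\textbf{(R1)} One has $|A(k)_\tors|\le C'(d,r)$.

\textbf{(R2)} If $A$ is generic and has a $k$-rational isogeny of prime degree $p$, with $p$ unramified in $k$, then $p\le C'(d,r)$.
\end{thm}

\begin{proof}
Suppose first that $A$ is not generic. Over $kF(A[15])$, it is a successive extension of semistable, geometrically simple abelian varieties, and it is enough to bound the torsion of each. Elliptic curves are covered by Merel's theorem \cite{Merel}. Any other factor has multiplication by $F$. By the classification of endomorphism algebras \cite{Sh63}, it is a surface with quaternionic multiplication or has complex multiplication. It then has good reduction everywhere, and reduction at places above $2$ and $3$ bounds its torsion in terms of $d$.

Now let $A$ be generic. The group $G_k$ acts on $\End(A_{\Qb})=\Ocal$. This action is nontrivial, since the trace of $\delta$ on the Lie algebra is $\delta\notin k$. Hence, if $P$ generates a $G_k$-stable subgroup, its annihilator $I\subset\Ocal$ is stable under conjugation. We can write $I=N\mathfrak a$, with $N$ an integer and $\mathfrak a$ dividing $(\delta)$, and the order of $P$ is at most $DN$.

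\textbf{(R1)} Let $P\in A(k)_\tors$. The module $\mathfrak aP\cong\Ocal/N$ has a generator $P'\in A(K)$. Let $w$ be the greatest common divisor of $N$ and of the number of roots of unity in $K$. Then $e_{N/w}(wP',\tau wP')=e_N(P',\tau P')^w=1$, so $wP'$ is scalar isotropic of level $N/w$. Theorem \ref{thmmain} bounds $N$, hence the exponent and the order of $A(k)_\tors$.

\textbf{(R2)} We can assume that $p$ is odd and unramified in $K_0$. If $P$ generates the kernel, then $I=(p)$ and $G_K$ acts on $P$ by a character $\theta$ with values in $\F_p^\times$. If $e_p(P,\tau P)\ne1$, then $\theta^2\equiv\nu\bmod p$. This is impossible, as $p$ is unramified in $K$ and so $\nu$ maps $G_K$ onto $\F_p^\times$. Thus $P$ is scalar isotropic and Theorem \ref{thmmain} applies.
\end{proof}

\subsection{Bounds in terms of a number of places}

\begin{lem}\label{lemrank}
Fix a number field $K\supset K_0$, a prime $\ell$ and integers $e,s$. The rank of $E(K')$ is bounded when $K'/K$ runs through the Galois $\ell$-extensions of degree at most $e$ ramified at no more than $s$ places.
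\end{lem}

\begin{proof}
We can assume that $E[\ell]\subset E(K)$. Let $S$ consist of the places ramified in $K'$, the bad places of $E$ and those above $\ell\infty$. By Kummer theory and Shapiro's lemma, $E(K')/\ell$ embeds in $H^1(G_{K,S},\F_\ell[\operatorname{Gal}(K'/K)])^2$. The group ring is a successive extension of trivial modules, and $\dim H^1(G_{K,S},\F_\ell)\le|S|+\dim\operatorname{Cl}(K)[\ell]$ because $\mu_\ell\subset K$. So the rank is at most $2e(|S|+\dim\operatorname{Cl}(K)[\ell])$.
\end{proof}

\begin{cor}\label{corplaces}
Let $D\ne3$, let $k\not\supset F$ be a number field and let $s\ge0$. For the Picard threefolds $A/k$ which are semistable at all but at most $s$ places, $|A(k)_\tors|$ is bounded. So are the prime degrees of the $k$-rational isogenies of the generic ones.
\end{cor}

\begin{proof}
Here $\Ocal^\times=\{\pm1\}$. By Definition-Proposition \ref{defKA}, $K_A/K$ is a $2$-extension of bounded degree with a bounded number of ramified places. We apply Lemma \ref{lemrank} and Theorem \ref{thmmazur}.
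\end{proof}

\subsection{The case of Picard curves}

Let $D=3$. For a quartic $f$ of discriminant $\Delta\ne0$, the jacobian $J_f$ of $y^3=f(x)$ is a Picard threefold, as one sees on the differentials $dx/y$, $dx/y^2$ and $x\,dx/y^2$.

\begin{cor}\label{corpicard}
After a finite extension of $K_0$, the following holds for every number field $k$ not containing $\sqrt{-3}$.

$(a)$ The conclusions of Theorem \ref{thmmazur} hold for $J_f$, for every separable quartic $f\in k[x]$, with $d=[k:\Q]$ and $r$ the rank of $y^2=x^3+1$ over $kK_0(\Delta^{1/6})$.

$(b)$ For the smooth curves $y^3=x(x-1)(x-a)(x-b)$ with $a,b\in k$, the torsion of $J_f(k)$, and the prime degrees of the $k$-rational isogenies if $J_f$ is generic, are bounded in terms of $k$ and of the number of finite places $v$ such that
\[ v\big(ab(a-1)(b-1)(a-b)\big)\not\equiv0\bmod3. \]
\end{cor}

\begin{proof}
Rescaling $x$ and $y$ by the leading coefficient of $f$ makes $f$ monic and multiplies $\Delta$ by a sixth power. Let $U$ be the space of separable monic quartics over $K_0$. The formulas defining $\chi$ and $\varepsilon_3$ define characters of the fundamental group of $U$. The first has values in $\Ocal^\times=\mu_6$. Indeed, this holds on the geometric fundamental group, whose monodromy is integral and unitary, and at a rational point by Definition-Proposition \ref{defKA} $(a)$.

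Now $\operatorname{Pic}(U)=0$, and the units of $U$ are generated by the constants and $\Delta$. So each of the two characters is the Kummer character of the sixth root of a function $u\Delta^e$ with $u\in K_0^\times$. We adjoin to $K_0$ the sixth roots of the two constants $u$. Then $K_{J_f}\subset K(\Delta^{1/6})$, which proves $(a)$.

In case $(b)$, $\Delta$ is the square of $ab(a-1)(b-1)(a-b)$. Hence $K(\Delta^{1/6})/K$ is cyclic of degree $1$ or $3$, and unramified outside $3$ and the places counted in the statement. We conclude by Lemma \ref{lemrank} with $\ell=3$.
\end{proof}

\end{document}
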